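\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\myparagraph}[1]{{\medskip\noindent\textbf{#1}}}
\newcommand{\mycase}[1]{{\underline{Case~#1}:}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\rw}{\mathrm{rw}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}[1]{\lVert #1\rVert}
\newcommand{\cont}[1]{\langle #1\rangle}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}

\title{Computing the Rank-Width of Planar Graphs in Polynomial Time}
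\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rank-width of a graph is the least $k$ for which its vertex set can be split recursively, down to single
vertices, along cuts of rank at most $k$ over the binary field. It is NP-hard to compute, and even to approximate
within a constant factor. On planar graphs, branch-width and carving-width can be computed in polynomial time,
but the known method needs the value of a cut to be a sum of local contributions, and the rank is not such a sum.
(i) We prove that the rank-width of a planar graph can be computed exactly in deterministic polynomial time.
(ii) We prove the same for maximum matching width.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Rank-width measures how well a graph can be taken apart along cuts with a simple adjacency pattern.
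For a graph $G=(V,E)$ and a set $X\subseteq V$, the \emph{cut-rank} $\rho(X)$ is the rank over $\FF$ of the
submatrix of the adjacency matrix with rows $X$ and columns $V\setminus X$. A \emph{decomposition} of $G$ is a
tree with leaf set $V$ whose internal nodes have degree $3$. Each edge of this tree splits $V$ in two, and so
has a cut-rank. The \emph{rank-width} $\rw(G)$ is the least $k$ such that, in some decomposition, all these
cut-ranks are at most $k$.

Oum and Seymour~\cite{OS06} introduced this parameter in order to approximate clique-width. Many hard problems
become tractable when it is bounded~\cite{CMR00}, and in quantum information it appears as the entanglement
width of a graph state~\cite{VMDB06}.

Computing rank-width is NP-hard (see~\cite{Oum17}). Bonnet~\cite{Bon26} has recently shown that no constant-factor
approximation is possible unless $\mathrm{P}=\mathrm{NP}$, even for cubic bipartite graphs. For fixed $k$,
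whether $\rw(G)\le k$ can be decided in polynomial time~\cite{OS07,HO08}, and Korhonen and Oum~\cite{KO26} do so
in time $2^{O(k^2)}n^{O(1)}$. Few classes of unbounded rank-width are known to admit an exact polynomial-time
algorithm. Oum's survey~\cite{Oum17} lists bipartite circle graphs and raises the problem of finding more.

Planar graphs are a natural candidate, because the ratcatcher algorithm of Seymour and Thomas~\cite{ST94}
computes their branch-width and carving-width in polynomial time. For rank-width, that algorithm gives a
constant-factor approximation: rank-width is essentially at most branch-width~\cite{Oum08}, and planar graphs
with an edge have treewidth below $72\,\rw(G)$~\cite{FOT10}. To our knowledge, the complexity of the exact
problem has been open. The parameterized algorithms take exponential time here, since the $j\times j$ grid has
rank-width $j-1$~\cite{Jel10}.

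The ratcatcher treats a cut as a closed curve and its value as the length of this curve. Cut-rank does not behave
like a length. For example, if the edges of a cut form a cycle of length $2j$ then its rank is $j-1$, and deleting
any one of these edges raises the rank to $j$.

\myparagraph{Our contributions.}
We settle the planar case with the following theorem, whose proof is completed in Section~\ref{sec:algorithm}.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that computes the rank-width of a given planar graph.
\end{theorem}

The proof first expresses the condition $\rw(G)>k$ as an exponentially large system of linear equations over
$\FF$, with one equation for every three cuts of rank at most $k$ that sum to zero (Section~\ref{sec:labelings}).
The main step shows that if three such cuts cannot be improved by a small modification, then together they
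have treewidth bounded by a constant independent of $k$ (Section~\ref{sec:structure}). This lets us replace the
system by an equivalent one of polynomial size.

\smallskip
The \emph{maximum matching width}~\cite{Vat12} is defined like rank-width, except that the value of a cut is the
size of a largest matching among its edges. It is also NP-hard to compute~\cite{AJ17}. Our method applies to it
with one lemma changed (see Appendix~\ref{sec:mm}).

\begin{theorem}\label{thm:mm}
There is a deterministic polynomial-time algorithm that computes the maximum matching width of a given planar graph.
\end{theorem}

In both theorems the degree of the polynomial is a very large constant. The algorithms return the value of the
parameter, and we do not address how to construct an optimal decomposition.

\myparagraph{Other related work.}
Planarity does not make every width parameter easy. Cutwidth and pathwidth are NP-hard on planar graphs of
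maximum degree $3$~\cite{MS88}, and K\"uhn~\cite{Kuh26} has shown the same for treedepth, under Turing reductions.

Several of our tools have precedents. Encoding a tangle of an embedded graph by a quantity that is additive on
short cycles is the idea behind the slopes of Robertson and Seymour~\cite{RS94}, which underlie the ratcatcher.
Klein and Marx~\cite{KM14} derived a treewidth bound from local optimality in their work on planar subset TSP.
Replacing pieces with a small boundary by equivalent representatives is standard in
kernelization~\cite{BFLPST16}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

The rank-width of a graph is the maximum over its components, so we let $G=(V,E)$ be a connected simple plane graph
with $n\ge3$ vertices. In any graph, $N(W)$ is the set of vertices outside $W$ with a neighbor in $W$.
Sets are added by symmetric difference. Asymptotic notation hides only absolute constants. We use the following
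consequence of Euler's formula.

\begin{observation}\label{obs:euler}
A simple bipartite planar graph has at most twice as many edges as vertices. So if all vertices in one class
have degree at least $3$, then this class is at most twice as large as the other.
\end{observation}

\myparagraph{Links and chains.}
We define a multigraph $D$ whose \emph{nodes} are the vertices and faces of $G$. Its edges are called \emph{links},
and are of two kinds.
\begin{itemize}[nosep]
\item For each edge $uv$ of $G$, a \emph{crossing link} joins the faces on its two sides (it may be a loop).
This link \emph{touches} $u$ and $v$.
\item For each vertex $v$ and each face $f$ incident with $v$, a \emph{corner link} $(v,f)$ joins $v$ and $f$.
This link \emph{touches} $v$.
\end{itemize}
A \emph{chain} is a set $F$ of links. Its \emph{boundary} $\partial F$ is the set of nodes of odd degree in $F$,
and $F$ is a \emph{cycle} if $\partial F=\emptyset$. For $X\subseteq V$, let $\delta(X)$ consist of the crossing links
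of the edges between $X$ and $V\setminus X$. By planar duality, the chains $\delta(X)$ are exactly the cycles
without corner links.

\myparagraph{Costs.}
Let $\hat G$ be obtained from $G$ by adding a pendant edge at $v$ for each corner link $(v,f)$. Then $\hat G$ is
planar and its edges correspond to links, so a chain $F$ is also a subgraph of $\hat G$. Let $M(F)$ be the adjacency
matrix of this subgraph over $\FF$, and $\nu(F)$ its matching number. The \emph{cost} of $F$ is the integer
$\cost F=\frac12\operatorname{rank}M(F)$. Note that $\cost{\delta(X)}=\rho(X)$.

For $Y\subseteq V$, let $F-Y$ consist of the links of $F$ that touch no vertex of $Y$. Let $\tau(F)$ be the least
size of a set $Y$ with $F-Y=\emptyset$.

\begin{observation}\label{obs:cost}
For all chains $F,F'$ and all $Y\subseteq V$:
\begin{enumerate}[{\rm(a)},nosep]
\item $\cost{F+F'}\le\cost F+\cost{F'}$, with equality if no vertex is touched by both chains.
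\item $\cost F-|Y|\le\cost{F-Y}\le\cost F$. The first inequality is tight if every vertex of $Y$ is touched by a
corner link of $F$.
\item $\cost F\le\tau(F)\le2\nu(F)\le10\cost F$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) holds because $M(F+F')=M(F)+M(F')$. Deleting a vertex lowers the rank by at most $2$, and by exactly $2$
if it has a pendant neighbor. This gives (b) and $\cost F\le\tau(F)$. The vertices of $G$ covered by a maximum matching
witness $\tau(F)\le2\nu(F)$. Contracting this matching and $5$-coloring the resulting planar graph yields an induced
matching of $F$ with at least $\nu(F)/5$ edges, so $\cost F\ge\nu(F)/5$.
\end{proof}

\myparagraph{Triples and width.}
Let $\Phi$ be the subgroup of $\FF^3$ with nonzero elements $c_1=(0,1,1)$, $c_2=(1,0,1)$ and $c_3=(1,1,0)$.
A \emph{$\Phi$-chain} is a map $\varphi$ from links to $\Phi$, or equivalently three chains
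$\varphi_1,\varphi_2,\varphi_3$ that sum to zero. Its boundary is taken coordinatewise, its \emph{support} is
$\varphi_1\cup\varphi_2\cup\varphi_3$, and its cost is $\cost\varphi=\max_i\cost{\varphi_i}$. Any two coordinates cover
the support. For a chain $F$ and $c\in\Phi$, the $\Phi$-chain $cF$ has value $c$ on $F$ and $0$ elsewhere.
A \emph{triple} is a $\Phi$-chain whose coordinates are cycles.

The \emph{contacts} of a link are its ends and the vertices it touches. The \emph{contact graph} of a chain $F$
has a clique on the contacts of each link of $F$, and its treewidth is the \emph{width} of $F$. The \emph{closure}
$\cl(F)$ is obtained from $F$ by adding every corner link $(v,f)$ such that $v$ and $f$ are contacts of one crossing
link of $F$. It has the same contact graph as $F$. The width and closure of a $\Phi$-chain are those of its support.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
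\section{Rank-Width and Labelings of Cycles}\label{sec:labelings}

In this section we restate the problem in terms of linear equations. Let $\calC_k$ be the set of cycles of cost at
most $k$. A map $b$ from a set of cycles to $\FF$ is \emph{additive} if $b(\varphi_1)+b(\varphi_2)+b(\varphi_3)=0$
for every triple $\varphi$ whose coordinates lie in this set. Fix a root $r\in V$. For $k\ge1$, a \emph{$k$-labeling}
is an additive map $b:\calC_k\to\FF$ with $b(\delta(r))=1$ and $b(\delta(v))=0$ for all vertices $v\ne r$.

We use the duality theorem of Robertson and Seymour~\cite{RS91}, which applies because $\rho$ is symmetric and
submodular (see~\cite{Oum17}). It says that if $\rw(G)>k$ then there is a \emph{tangle}: a family of subsets of $V$,
called \emph{small}, such that $X$ or $V\setminus X$ is small whenever $\rho(X)\le k$, no three small sets cover $V$,
and no set $V\setminus\{v\}$ is small.

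\begin{lemma}\label{lem:labeling}
For $k\ge1$, a $k$-labeling exists if and only if $\rw(G)>k$.
\end{lemma}

\begin{proof}
$(\Rightarrow)$ Let $b$ be a $k$-labeling, and suppose that some decomposition has all cut-ranks at most $k$.
Root it at $r$. For disjoint $X,Y$ we have $\delta(X\cup Y)=\delta(X)+\delta(Y)$, so by induction
$b(\delta(X))=0$ for the set $X$ of leaves below any tree edge. For $X=V\setminus\{r\}$ this contradicts
$b(\delta(r))=1$.

$(\Leftarrow)$ Fix a face $f_v$ at each vertex $v$. For each corner link $(v,f)$, going around $v$ gives a set of
crossing links that touch $v$ and have boundary $f+f_v$. Substituting these sets for the corner links is a linear map.
A cycle $F$ has an even number of corner links at each vertex, so its image is a cycle $\delta(X)$.
Let $Y$ be the set of vertices touched by corner links of $F$. Then $\delta(X)-Y=F-Y$, and
Observation~\ref{obs:cost}(b) gives $\rho(X)\le|Y|+\cost{F-Y}=\cost F$.

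Now take a tangle. For $F\in\calC_k$, let $X_F$ be the small one among $X$ and $V\setminus X$, and put $b(F)=1$
exactly when $r\in X_F$. For a triple $\varphi$, the set $X_{\varphi_1}+X_{\varphi_2}+X_{\varphi_3}$ has an empty cut
and is not $V$, so it is empty. Thus $b$ is additive. Singletons are small, so $b$ is a $k$-labeling.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Structure of Irreducible Triples}\label{sec:structure}

A \emph{reduction} of a triple $\varphi$ is a nonzero triple $\psi$, supported in $\cl(\varphi)$, such that
\[
\cost\psi\le\cost\varphi/10,\qquad\text{and}\qquad
\cost{\varphi_i+\psi_i}\le\cost{\varphi_i}-3\quad\text{whenever }\psi_i\ne0 .
\]
A triple is \emph{irreducible} if it has no reduction. This section proves the structural result on which our
algorithm rests.

\begin{theorem}\label{thm:structure}
There is an absolute constant $t_0$ such that, in every connected simple plane graph, every irreducible triple has
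width at most $t_0$.
\end{theorem}

In Section~\ref{subsec:skeleton} we represent the triple by a flow on a plane graph $Q$. In
Section~\ref{subsec:tubes} we show that almost all of $Q$ consists of long narrow pieces, called tubes.
In Section~\ref{subsec:rerouting} we show that the tubes between short faces have little total length.
In Section~\ref{subsec:proof} we conclude that every vertex of $Q$ is close to one of $O(1)$ long faces.

Throughout, $\varphi$ is a fixed nonzero irreducible triple, and all chains lie in $\cl(\varphi)$. We may assume
that the contact graph of $\varphi$ is connected. Indeed, the part of $\varphi$ in one component is a triple, and by
Observation~\ref{obs:cost}(a) a reduction of this part is a reduction of $\varphi$.

\subsection{The Skeleton}\label{subsec:skeleton}

A \emph{flow} on a loopless multigraph assigns elements of $\Phi$ (or of $\FF$) to the edges so that the values at each
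vertex sum to zero. The values on any cut then sum to zero as well. For a flow $a$ and disjoint vertex sets $X,Y$, let
$a(X,Y)$ be the sum of $a$ over the edges between $X$ and $Y$.

The number of links of $\varphi$ says little about its cost, as a large star costs only $1$. The lemma below,
proved in Appendix~\ref{sec:skeleton}, provides a graph in which counting vertices does estimate cost. One should
think of $\varphi[W]$ as the part of $\varphi$ that lies over $W$.

\begin{lemma}\label{lem:skeleton}
There is a connected loopless plane multigraph $Q$, whose $q\le60\cost\varphi$ vertices are nodes of $D$, a
$\Phi$-valued flow $a$ on $Q$, and a $\Phi$-chain $\varphi[W]$ for each $W\subseteq V(Q)$, such that:
\begin{enumerate}[label={\rm(s\arabic*)},nosep]
\item $\partial\varphi[W]$ has value $a(y,W)$ at each $y\in N(W)$ and is zero elsewhere.
\item For disjoint sets $W_1,W_2,\ldots$ and each coordinate $i$,
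\[
\textstyle \bigl\lVert\varphi_i+\sum_j\varphi_i[W_j]\bigr\rVert+\sum_j\cost{\varphi_i[W_j]}\;\le\;\cost{\varphi_i}+4\sum_j|N(W_j)| .
\]
\item $\cost{\varphi[W]}\le|W|+|N(W)|$, and at least two coordinates $i$ satisfy
$|W|\le60\cost{\varphi_i[W]}+65|N(W)|$.
\item Let $R\subseteq V(Q)$. Every map from $R$ to $\FF$ (resp.\ $\Phi$) that sums to zero on each component of $Q[R]$
is the boundary of a chain (resp.\ $\Phi$-chain) of cost at most $4|R|$.
\item The width of $\varphi$ is $O(\tw(Q)+1)$.
\end{enumerate}
\end{lemma}

Our first use of irreducibility is to show that no small part of $\varphi$ has a much cheaper substitute.

\begin{lemma}\label{lem:patch}
Let $W\subseteq V(Q)$ with $|W|\le q/1200$, and let $\theta$ be a $\Phi$-chain with
$\partial\theta=\partial\varphi[W]$. Then $|W|\le1400\,(\cost\theta+|N(W)|)$.
\end{lemma}

\begin{proof}
We may assume that $W\ne\emptyset$, so $N(W)\ne\emptyset$. Let $\xi=\cost\theta+4|N(W)|+3$. If the lemma fails then
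$|W|>200\xi$. By (s3), two coordinates of $\varphi[W]$, say the first two, have cost at least $3\xi$.

If $\cost{\varphi_3[W]}\ge\xi$, take $\psi=\varphi[W]+\theta$. By (s2), each $i$ satisfies
$\cost{\varphi_i+\psi_i}\le\cost{\varphi_i}-\cost{\varphi_i[W]}+\xi-3\le\cost{\varphi_i}-3$.

Otherwise take $\psi=(\omega,\omega,0)$ with $\omega=\varphi_1[W]+\theta_1$. The first coordinate is estimated as
before. For the second, $\varphi_2+\omega=(\varphi_2+\varphi_2[W])+\varphi_3[W]+\theta_1$ has cost at most
$\cost{\varphi_2}-3\xi+\xi+(\xi-3)$.

In both cases $\cost\psi\le2|W|\le q/600\le\cost\varphi/10$. So $\psi$ is a reduction, a contradiction.
\end{proof}

\subsection{Tubes}\label{subsec:tubes}

A \emph{tube} $T=(A,U,B)$ consists of three disjoint nonempty sets, each inducing a connected subgraph of $Q$, with
\[
N(U)\subseteq A\cup B,\qquad |A|,|B|\le10^{-5}|U|,\qquad |U|\le q/1200 .
\]
We call $A,B$ its \emph{ports} and $U$ its \emph{interior}. For a flow $z$ on $Q$ we write $z_T=z(A,U)=z(B,U)$.

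Choose one vertex in each port, and let $o_T$ be the set of these two vertices. By (s1) and (s4), there is a $\Phi$-chain
$\theta_T$ of cost at most $4(|A|+|B|)$ such that $\varphi\cont T=\varphi[U]+\theta_T$ has boundary $a_To_T$.
By (s3), $\cost{\varphi\cont T}\le2|U|$. Since the ports are small, Lemma~\ref{lem:patch} implies:
\begin{equation}\label{eq:tube}
\text{if }\partial\theta=\partial\varphi[U]\text{ and }\cost\theta\le y+4(|A|+|B|),\text{ then }|U|\le2000\,y .
\end{equation}

If $a_T$ were $0$, then \eqref{eq:tube} would apply to $\theta_T$ with $y=0$. So $a_T\ne0$, and exactly two coordinates of
$\varphi\cont T$ have boundary $o_T$. Let $\pi_T$ be the cheaper of the two, and call $l_T=\cost{\pi_T}$ the
\emph{length} of $T$. Applying \eqref{eq:tube} to $a_T\pi_T+\theta_T$, we get
\begin{equation}\label{eq:length}
|U|/2000\;\le\;l_T\;\le\;2|U| .
\end{equation}

\begin{observation}\label{obs:sides}
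Exactly two faces of $Q$, called the \emph{sides} of $T$, have a boundary walk that passes through $U$ from one port to
the other. Each of them does so once, and has at least $|U|/8000$ vertices in $U$.
\end{observation}

\begin{proof}
Every component of $Q-U$ contains a port. If the ports were in different components, the edges between $A$ and $U$
would form a cut, contradicting $a_T\ne0$. So both $Q[U]$ and $Q-U$ are connected, and the edges leaving $U$ form a simple
cycle in the dual of $Q$. As $A$ and $B$ are disjoint and connected, planarity forces the edges to $A$ to be consecutive on
this cycle. The sides are the two faces where the cycle switches between $A$ and $B$. For the last statement, apply (s4)
to $A\cup B$ together with the passage through $U$, and use \eqref{eq:tube}.
\end{proof}

A \emph{system} is a family of pairwise vertex-disjoint tubes. We show next that a set with few neighbors contains a
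system that fills a constant fraction of it, and then that this fraction can be made close to $1$.

\begin{lemma}\label{lem:some-tubes}
There is an absolute constant $c>0$ with the following property. For each $\eta>0$ there is $g$ such that every
$J\subseteq V(Q)$ with $|J|\ge g(|N(J)|+1)$ contains a system in which each port has size at most $g$, the ports have
total size at most $\eta|J|$, and the interiors have total size at least $c|J|$.
\end{lemma}

\begin{proof}
By the planar separator theorem~\cite{LT80}, deleting $O(\sqrt{|J|})$ vertices from $Q[J]$ leaves components of size at
most $|J|/2400$. Let $W$ be a union of such components with $|J|/2400\le|W|\le|J|/1200$, and let $P=N(W)$. The ratio
$|P|/|W|$ is as small as we wish if $g$ is large. Let $H=Q[W\cup P]$, and let \emph{layer} $i$ consist of the vertices at
distance $i$ from $P$ in $H$. Let $H_i$ be induced by layers $0,\ldots,i$. Suppose that $H_i$ has $\kappa_i$ components, of
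which $n_i$ meet layer $i$. Then $|P|\ge n_0\ge n_1\ge\cdots$. A component of $H_i$ that misses layer $i$ is a
component of $H$, so $\kappa_i-\kappa_\infty\le n_i$.

We first bound $\sum_in_i$ from below by a moat-growing argument (cf.~\cite{GW95}). Each of the $\kappa_{i-1}-\kappa_i$
merges of components at step $i$ is realized by a path between two vertices of $P$ with at most $2i$ inner vertices.
Let $R$ be the union of $P$ and these paths. Then $|R|\le|P|+2\sum_i(\kappa_i-\kappa_\infty)\le|P|+2\sum_in_i$, and two vertices
of $P$ are connected in $Q[R]$ exactly when they are connected in $H$. By (s1), $\partial\varphi[W]$ sums to zero on each
component of $H$. So (s4) and Lemma~\ref{lem:patch} give $|W|=O(|R|)$. Hence, for large $g$, we have
$\sum_in_i\ge2\alpha|W|$ with an absolute constant $\alpha>0$.

A \emph{$w$-slab} is the subgraph induced by layers $jw+1,\ldots,(j+1)w$, for some $j\ge0$. A \emph{$w$-strand} is a
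component of a $w$-slab that meets its last layer, and hence meets all of its layers. Let $s(w)$ be the number of
$w$-strands. Then $s(w)\ge\sum_{j\ge1}n_{jw}$, so $w\,s(w)\ge\sum_in_i-w|P|$.

Let $d$ be a large multiple of $3$, depending on $\eta$, and fix $j_0$ with $(24/25)^{j_0}<\alpha$. For large $g$, every
$w\le d^{j_0}$ satisfies $\alpha|W|\le w\,s(w)\le|W|$. Therefore some $w\in\{1,d,\ldots,d^{j_0-1}\}$ has
$s(w)\le\frac{25}{24}\,dh$, where $h=s(dw)$.

Each $dw$-slab consists of $d$ consecutive $w$-slabs, and each $dw$-strand $K$ contains at least one $w$-strand from each of
them. Call a pair $(K,i)$, for $1\le i\le d$, \emph{good} if $K$ contains only one $w$-strand from the $i$th of these slabs,
and this strand has at most $24w/\alpha$ vertices. At most $s(w)-dh\le dh/24$ pairs fail the first condition. At most
$\alpha|W|/(24w)\le dh/24$ pairs fail the second. So for at least $3h/4$ strands $K$ there are good pairs $(K,i)$ and $(K,i')$
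with $i\le d/3$ and $i'>2d/3$.

For such a $K$, let $A$ and $B$ be the two corresponding $w$-strands. Take a path that descends through $K$, one layer at a
time. At least $dw/3$ of its vertices lie strictly between slabs $i$ and $i'$. Let $U$ be the component of $Q-A-B$
containing them. All vertices of $K$ in the last layer of slab $i$ are in $A$, and those in the last layer of slab $i'$ are
in $B$. So $U$ stays strictly between these two layers, and $U\subseteq K$. Also $|A|,|B|\le72|U|/(\alpha d)$.

Thus, for large $d$ and $g$, the sets $(A,U,B)$ form a system whose ports satisfy both bounds. The interiors have total size
at least $dwh/4\ge\alpha|J|/9600$.
\end{proof}

\begin{lemma}\label{lem:many-tubes}
For each $\varepsilon>0$ there is $g$ such that every $J\subseteq V(Q)$ contains a system, with ports of size at most $g$,
whose interiors cover all but at most $\varepsilon|J|+g(|N(J)|+1)$ vertices of $J$.
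\end{lemma}

\begin{proof}
The statement is trivial for $\varepsilon=1$. Assuming it for $\varepsilon$ and $g$, we prove it for $(1-c/2)\varepsilon$.
Let $g'\ge g$ be given by Lemma~\ref{lem:some-tubes} for $\eta=c\varepsilon/(2g+2)$. If $|J|<g'(|N(J)|+1)$, take the empty
system. Otherwise take the system from Lemma~\ref{lem:some-tubes}, and let $J'$ be the set of vertices of $J$ outside its
tubes. Then $|J'|\le(1-c)|J|$ and $|N(J')|\le|N(J)|+\eta|J|$. Add the system that our assumption provides in $J'$.
The number of uncovered vertices is at most
\[
\eta|J|+\varepsilon(1-c)|J|+g\,(|N(J)|+\eta|J|+1)\;\le\;(1-c/2)\,\varepsilon|J|+g'(|N(J)|+1).\qedhere
\]
\end{proof}

\subsection{Rerouting the Flow}\label{subsec:rerouting}

Fix a system $\calT$. Its \emph{junctions} are the components that remain when all its interiors are deleted from $Q$.
Up to an error proportional to the size of the junctions, a tube behaves like an edge of length $l_T$ that is paid for in
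the two coordinates where $a_T$ equals $1$. The next lemma makes this precise.

For a $\Phi$-valued flow $z$ on $Q$, let $a'=a+z$ and $\calT_z=\{T\in\calT:z_T\ne0\}$. Coordinate $i$ is \emph{affected} if
$z_{T,i}=1$ for some $T\in\calT$. Reading coordinates as the integers $0$ and $1$, define
\[
\Delta_i(z)\;=\;\textstyle\sum_{T\in\calT_z}l_T\,(a_{T,i}-a'_{T,i}).
\]

\begin{lemma}\label{lem:reroute}
Suppose that $\calT_z\ne\emptyset$, that the interiors in $\calT_z$ have total size at most $q/3000$, and that the junctions
containing ports of $\calT_z$ have total size at most $m$. Then $\Delta_i(z)\le40m$ for some affected coordinate $i$.
\end{lemma}

\begin{proof}
Suppose not. All sums below range over $\calT_z$. By (s2) and the bound on $\cost{\theta_T}$,
\begin{equation}\label{eq:remove}
\textstyle\bigl\lVert\varphi_i+\sum\varphi_i\cont T\bigr\rVert\;\le\;\cost{\varphi_i}-\sum\cost{\varphi_i\cont T}+12m .
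\end{equation}
Since $z$ is a flow, $\sum z_To_T$ sums to zero on each junction. By (s4), it is the boundary of a $\Phi$-chain $\theta$ with
$\cost\theta\le4m$. Let $\Lambda_i=\sum(\cost{\varphi_i\cont T}-l_Ta'_{T,i})$. As $\cost{\varphi_i\cont T}\ge l_Ta_{T,i}$, we have
$\Lambda_i\ge\Delta_i(z)$.

\smallskip\noindent\mycase{1} $\Lambda_i\ge20m$ for all $i$. Take the triple $\psi=\theta+\sum(\varphi\cont T+a'_T\pi_T)$.
By \eqref{eq:remove}, $\cost{\varphi_i+\psi_i}\le\cost{\varphi_i}-\Lambda_i+16m\le\cost{\varphi_i}-4m$ for all $i$.

\smallskip\noindent\mycase{2} $\Lambda_i<20m$ for some $i$, say $i=3$. This coordinate is not affected, so $z_T=c_3$ for all
$T\in\calT_z$, and $\Lambda_1,\Lambda_2>40m$. Write $\Lambda_3=\sum e_T$, where $e_T=\cost{\varphi_3\cont T}-l_Ta_{T,3}\ge0$. Take
\[
\psi=(\omega,\omega,0),\qquad\text{where}\quad \omega=\theta_1+\textstyle\sum\bigl(\varphi_1\cont T+a'_{T,1}\,\varphi_3\cont T\bigr).
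\]
If $a'_{T,1}=1$ then $a_T=c_1$, and so $\partial\varphi_3\cont T=o_T$. Hence each summand has boundary
$(a_{T,1}+a'_{T,1})\,o_T=o_T$, and $\omega$ is a cycle. Apart from adding $\theta_1$, adding $\omega$ replaces $\varphi_1\cont T$ by
$a'_{T,1}\varphi_3\cont T$ in the first coordinate, and $\varphi_2\cont T$ by $(1-a'_{T,1})\varphi_3\cont T$ in the second. Checking
the three values of $a_T$, the replacement in coordinate $i\in\{1,2\}$ costs at most $l_Ta'_{T,i}+e_T$. By \eqref{eq:remove},
$\cost{\varphi_i+\omega}\le\cost{\varphi_i}-\Lambda_i+\Lambda_3+16m\le\cost{\varphi_i}-4m$.

\smallskip
In both cases $\cost\psi\le4\sum|U|+4m$. Since $40m<\Delta_i(z)\le2\sum|U|$ for an affected $i$, we get
$\cost\psi\le5\sum|U|\le q/600$. So $\psi$ is a reduction, a contradiction.
\end{proof}

We apply the lemma to flows around faces. For a set $X$ of faces of $Q$, let $\beta(X)$ be the $\FF$-valued flow given by
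the sum of their boundary walks. By Observation~\ref{obs:sides}, $\beta(X)_T=1$ if and only if exactly one side of $T$ is
in $X$. Face boundaries generate all flows, so each face $u$ has a \emph{potential} $\chi(u)\in\Phi$ with
$a=\sum_u\chi(u)\beta(u)$. Then $a_T$ is the sum of the potentials of the two sides of $T$.

Let $l_i(X)$ be the total length of the tubes $T\in\calT$ with $a_T=c_i$ and exactly one side in $X$. The \emph{load} of a
face is the total size of the interiors of the tubes that have it as a side. The load of a set of faces is the sum of their
loads.

\begin{corollary}\label{cor:faces}
Let $\calF$ be a set of faces, and let $X,Y\subseteq\calF$. Suppose that the junctions containing a port of a tube with a
side in $\calF$ have total size at most $m$, and let $\xi=40m$.
\begin{enumerate}[{\rm(a)},nosep]
\item If $X$ has load at most $q/3000$ and $\{i,j,j'\}=\{1,2,3\}$, then $l_i(X)\le|l_j(X)-l_{j'}(X)|+\xi$.
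\item If each of $X,Y$ has load at most $q/6000$ and constant potential, then the tubes with one side in $X$ and the other in
$Y$ have total length at most $3\xi$.
\end{enumerate}
\end{corollary}

\begin{proof}
If the $j$th coordinate of a flow $z$ is $\beta(X)$, then $\Delta_j(z)=l_i(X)+l_{j'}(X)-l_j(X)$. So (a) is
Lemma~\ref{lem:reroute} for $z=c_i\beta(X)$. (It is trivial when $\calT_z=\emptyset$.)

For (b), let $l$ be the total length in question, and assume that $l>\xi$. The two potentials then differ, say by $c_3$.
By (a), the smallest of $l_1(X),l_2(X),l_3(X)$ is at most $\xi$, and the other two differ by at most $\xi$. The smallest is
not $l_3(X)$, because $l_3(X)\ge l$. The same holds for $Y$. Further, $l_i(X\cup Y)=l_i(X)+l_i(Y)$ for $i=1,2$, and
$l_3(X\cup Y)=l_3(X)+l_3(Y)-2l$. By symmetry, assume that $l_2$ is the smallest for $X$.

If $l_2$ is also the smallest for $Y$, then $l_2(X\cup Y)\le2\xi$ and $l_1(X\cup Y)-l_3(X\cup Y)\ge2l-2\xi$. Part~(a) for
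$X\cup Y$ and $i=1$ gives $2l\le5\xi$.

If $l_1$ is the smallest for $Y$, take $z=c_1\beta(X)+c_2\beta(Y)$. Its coordinates are $\beta(Y)$, $\beta(X)$ and
$\beta(X\cup Y)$. So $\Delta_1(z)\ge l_3(Y)\ge l$, $\Delta_2(z)\ge l_3(X)\ge l$, and $\Delta_3(z)\ge2l-2\xi$.
Lemma~\ref{lem:reroute} gives $2l\le3\xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}\label{subsec:proof}

By (s5), we need to show that $\tw(Q)=O(1)$, so we may assume that $q\ge4\cdot10^8$. Call a face of $Q$ \emph{long} if it has
more than $10^{-8}q$ vertices, and \emph{short} otherwise. By Observation~\ref{obs:euler}, applied to the incidences between
vertices and faces, the number $L$ of long faces is $O(1)$. By Observation~\ref{obs:sides}, a short face has load at most
$q/12000$ in any system. The total load is at most $2q$. So any set of short faces can be partitioned into $O(1)$
\emph{groups}, each of constant potential and of load at most $q/6000$.

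We will show that every vertex $x$ of $Q$ is within distance $O(1)$ of a long face, unless $q=O(1)$. This is sufficient.
Adding a vertex inside each long face, adjacent to its whole boundary, then gives a connected planar graph of radius $O(1)$,
and planar graphs of radius $d$ have treewidth at most $3d+1$~\cite{RS84}.

Fix $x$. Let $\varepsilon>0$ be a small constant, chosen at the end, and let $g$ be given by Lemma~\ref{lem:many-tubes}.
Until $\varepsilon$ is chosen, the hidden constants depend on neither $\varepsilon$ nor $g$.

\myparagraph{A maximal system.}
Two faces are \emph{opposite} in a system if they are the sides of one of its tubes. A system is \emph{admissible} if
\begin{itemize}[nosep]
\item its ports have size at most $g$, and $x$ lies in no interior,
\item every tube has a long side, and
\item every short side is opposite to at least two long faces.
\end{itemize}
The empty system is admissible. Let $\calT$ be an admissible system whose interiors have the largest total size.

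For each tube $(A,U,B)\in\calT$, draw a curve between fixed points in its two sides, running close to $U$ and crossing exactly
the edges between $A$ and $U$. The curves can be drawn internally disjoint. They are the edges of a loopless plane multigraph
$\Gamma$, whose vertices are the sides and the long faces.

\begin{claim}\label{cla:ports}
Each junction of $\calT$ contains $O(1)$ ports.
\end{claim}

\begin{proof}
The junction lies in one region of $\Gamma$, and each tube with a port in it has its curve on the boundary of this region.
Add a vertex in the region and join it to all vertices of $\Gamma$ on the boundary. Each short face on the boundary now has
three neighbors among the long faces and the new vertex. By Observation~\ref{obs:euler}, there are at most $2(L+1)$ such
faces. At most two curves with the same ends border one region, so the boundary has $O(1)$ curves.
\end{proof}

\begin{claim}\label{cla:sides}
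Each short face $u$ is a side of $O(1)$ tubes of $\calT$.
\end{claim}

\begin{proof}
Fix a long face $f$, and suppose that $j\ge2$ curves join $u$ and $f$. They divide the sphere into $j$ open discs. All but
at most $L+1$ of these contain neither $x$ nor a vertex of $\Gamma$ that is a long face. Consider one such disc, bounded by the
curves of tubes $T,T'$ with interiors $U,U'$. It contains no vertex of $\Gamma$, since a short face inside it could only be opposite
to $f$. So it contains no curve and meets no other tube.

Let $U^*$ consist of $U$, $U'$ and the vertices of $Q$ in the disc. Each of $T,T'$ has exactly one port outside the disc, and the
edges leaving $U^*$ are those that join these two ports to $U$ and $U'$, respectively. Hence each component of $Q[U^*]$ contains
$U$ or $U'$. There is only one component, as otherwise $a_T$ would be the sum of $a$ over a cut.

If $|U^*|\le q/1200$, then $U^*$ and the two outer ports form a tube with sides $u$ and $f$. Substituting it for $T$ and $T'$
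contradicts the choice of $\calT$. So $|U^*|>q/1200$. Each vertex lies in the sets $U^*$ of at most two discs, and therefore
$j\le L+2401$.
\end{proof}

\myparagraph{Refining the largest junction.}
Let $H$ be a largest junction of $\calT$, and let $\mu=|H|$. Consider the short sides of the tubes with a port in $H$, and all
tubes of $\calT$ that have one of these sides. Let $J$ be the union of $H$ and the junctions containing ports of these tubes.
By Claims~\ref{cla:ports} and~\ref{cla:sides}, $|J|=O(\mu)$ and $J$ contains $O(1)$ ports.

Let $J'$ be $J$ without these ports and without $x$. Then $N(J')\subseteq J\setminus J'$, and this set has size $O(g)$. Apply
Lemma~\ref{lem:many-tubes} to $J'$, and call the resulting tubes \emph{new}. Each of them lies within one junction of $\calT$, and
together with $\calT$ they form a system $\calT'$. The junctions of $\calT'$ inside $J$ have total size
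\[
m\;=\;O(\varepsilon\mu+g^2).
\]

Let $\calF$ be the set of short sides of the new tubes in $H$. Call $u\in\calF$ \emph{old} if it is a side of a tube of
$\calT$, and \emph{fresh} otherwise. The boundary walk of $u$ meets $H$, and it can move between junctions of $\calT$ only through
tubes of $\calT$ with side $u$. So if $u$ is old, then it is a side of a tube of $\calT$ with a port in $H$. If $u$ is fresh, then
all tubes of $\calT'$ with side $u$ are new tubes in $H$. In both cases, every tube of $\calT'$ with side $u$ has its ports in $J$.
Thus Corollary~\ref{cor:faces} applies to $\calT'$, $\calF$ and $m$.

\begin{claim}\label{cla:total}
The new tubes in $H$ have total length $O(m)$.
\end{claim}

\begin{proof}
Partition $\calF$ into $O(1)$ groups. By Corollary~\ref{cor:faces}(b), the tubes with both sides in $\calF$ have total
length $O(m)$.

Any other new tube in $H$ has a long side. Its other side is fresh, for otherwise we could add this tube to $\calT$.
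Moreover, a fresh face is opposite in $\calT'$ to at most one long face, for otherwise we could add two tubes to $\calT$.

Fix a long face $f$, and partition the fresh faces opposite to $f$ into $O(1)$ groups. For a group $X$, all tubes between
$X$ and $f$ have the same value $a_T=c_i$. Every other tube with a side in $X$ has both sides in $\calF$. So
$l_j(X)=O(m)$ for $j\ne i$, and Corollary~\ref{cor:faces}(a) gives $l_i(X)=O(m)$. Summing over $X$ and $f$ proves the claim.
\end{proof}

By Claim~\ref{cla:total} and \eqref{eq:length}, the new interiors in $H$ have total size $O(m)$. The rest of $H$ has at most $m$
vertices. Hence $\mu\le C(\varepsilon\mu+g^2)$ for a constant $C$ independent of $\varepsilon$ and $g$. Choosing
$\varepsilon=1/(2C)$, we get $\mu=O(1)$.

If $\calT$ is empty, this says that $q=O(1)$. Otherwise the junction containing $x$ has $O(1)$ vertices and contains a port.
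This port meets the long side of its tube, so $x$ is within distance $O(1)$ of a long face. The proof of
Theorem~\ref{thm:structure} is complete.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Polynomial-Time Algorithm}\label{sec:algorithm}

In this section we show how to decide whether a $k$-labeling exists, which proves Theorem~\ref{thm:main}.
Let $t=t_0+4$, and call a chain or a $\Phi$-chain \emph{thin} if its width is at most $t$.

We first use Theorem~\ref{thm:structure} to discard all equations except those of thin triples
(Section~\ref{subsec:extension}). There are still exponentially many of these. However, a thin cycle can be cut at $O(1)$ nodes
into $O(1)$ pieces of cost far below $k$. Each piece can be exchanged for one of polynomially many representatives without raising
the cost of the cycle (Section~\ref{subsec:stock}). An exchange changes the label of the cycle by the label of a much cheaper
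cycle, and the labels of such cycles are determined by polynomially many variables (Section~\ref{subsec:cheap}).

\subsection{From Thin Triples to All Triples}\label{subsec:extension}

We need a version of Theorem~\ref{thm:structure} in which the modification avoids a given link.

\begin{lemma}\label{lem:avoid}
Let $\varphi$ be a triple that is not thin, with support $\Sigma$, and let $e\in\Sigma$ satisfy $e\notin\cl(\Sigma\setminus\{e\})$.
Then there is a nonzero triple $\psi$, supported in $\cl(\Sigma)\setminus\{e\}$, such that $\cost\psi<\cost\varphi/2$, and
$\cost{\varphi_i+\psi_i}<\cost{\varphi_i}$ whenever $\psi_i\ne0$.
\end{lemma}

\begin{proof}
We replace $e$ by a path that is too expensive for a reduction to use. Let $K=\cost\varphi$, let $v$ be a vertex touched by $e$,
and let $f$ be a face that is an end of $e$. Form $G'$ by drawing inside $f$ a sequence of $K$ nested triangles that share only $v$.
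They divide $f$ into faces $f_0,\ldots,f_K$, listed from the innermost, and we identify $f_K$ with $f$. Let $v_j\ne v$ be a vertex of the
$j$th triangle, and let $\Pi$ be the path of corner links $v,f_0,v_1,f_1,\ldots,v_K,f$. If $e$ is a crossing link with other end $f'$,
add $(v,f')$ to $\Pi$. Then $e+\Pi$ is a cycle.

Let $\varphi'=\varphi+\varphi(e)(e+\Pi)$. Its contact graph contains that of $\varphi$ with the at most four contacts of $e$ deleted. So its
width exceeds $t_0$, and it has a reduction $\psi$. Deleting $v$ and using Observation~\ref{obs:cost}, we see that for every chain
$F$ of $G$,
\begin{equation}\label{eq:detour}
\cost F+K-1\;\le\;\cost{F+e+\Pi}\;\le\;\cost F+K+1 .
\end{equation}
In particular, $\cost\psi\le(2K+1)/10<K/2$. The new nodes on $\Pi$ have degree $2$ in $\cl(\varphi')$, so each $\psi_i$ contains all or none
of the new links of $\Pi$. Containing all would cost at least $K$. Hence $\psi$ is supported in $\cl(\Sigma)\setminus\{e\}$. By
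\eqref{eq:detour}, a gain of $3$ for $\varphi'_i$ implies a gain of at least $1$ for $\varphi_i$.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $b_0$ map the thin cycles in $\calC_k$ to $\FF$, and suppose that $\sum_ib_0(\varphi_i)=0$ for every thin triple $\varphi$ of cost at most $k$.
Then $b_0$ extends to an additive map on $\calC_k$.
\end{lemma}

\begin{proof}
By induction on $K\le k$, we construct an additive map $b$ on $\calC_K$ that agrees with $b_0$ on thin cycles. For $K=0$ the only cycle
is $0$, and $b_0(0)=0$. Let $K\ge1$, and suppose that $b$ is given on $\calC_{K-1}$.

A \emph{shortcut} for a cycle $F$ of cost $K$ is a cycle $W$ with $\cost W<K/2$ and $\cost{F+W}<K$. The value $b(F+W)+b(W)$ is the same for
any two shortcuts $W,W'$, because the triples $(W,W',W+W')$ and $(F+W,F+W',W+W')$ have cost less than $K$. If $F$ is not thin, then a
reduction of $(F,F,0)$ has the form $(W,W,0)$ for a shortcut $W$, and we put $b(F)=b(F+W)+b(W)$. If $F$ is thin, we put $b(F)=b_0(F)$.

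\begin{claim}\label{cla:shortcut}
$b(F)=b(F+W)+b(W)$ for every cycle $F$ of cost $K$ and every shortcut $W$ for $F$.
\end{claim}

We only need to consider a thin $F$ that has a shortcut, and it suffices to find one shortcut $W$ for which $\Sigma=F\cup W$ is thin.
Choose $W$ to minimize $|\cl(\Sigma)|$ and, subject to this, $\cost W$. Suppose that $\Sigma$ is not thin. Then there is a link
$e\in W\setminus\cl(F)$, and we choose a crossing link if possible. If $e$ is a corner link, then all crossing links of $\Sigma$ are in $F$.
So in either case $e$ is not in the closure of $\cl(\Sigma)\setminus\{e\}$.

Apply Lemma~\ref{lem:avoid} to $(F,W,F+W)$ and $e$. If $\psi_1\ne0$, then $\psi_1$ is a shortcut and
$\cl(F\cup\psi_1)\subseteq\cl(\Sigma)\setminus\{e\}$. If $\psi_1=0$, then $\psi_2=\psi_3\ne0$, and $W+\psi_2$ is a cheaper shortcut contained in
$\cl(\Sigma)$. Both contradict the choice of $W$, which proves the claim.

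\smallskip
We now prove additivity for each triple $\varphi$ of cost at most $K$, by induction on $\sum_i\cost{\varphi_i}$. For thin triples it holds by
assumption. Otherwise let $\psi$ be a reduction. We have $b(\varphi_i)=b(\varphi_i+\psi_i)+b(\psi_i)$ for each $i$. This is trivial if $\psi_i=0$,
follows from additivity on $\calC_{K-1}$ if $\cost{\varphi_i}<K$, and is Claim~\ref{cla:shortcut} otherwise. Sum over $i$, and use
additivity for $\varphi+\psi$ and for $\psi$.
\end{proof}

\subsection{Cheap Cycles}\label{subsec:cheap}

From now on $k\ge k_0$, for a sufficiently large constant $k_0$. Let $\sigma=\lfloor k/250\rfloor$ and $R=60\sigma$. Call a cycle
\emph{cheap} if its cost is at most $\sigma$.

For each node $p$, fix a breadth-first search tree of $D$ rooted at $p$. Let $D_p$ be the set of links with both ends within distance $R$
of $p$. For $e\in D_p$, let $C_{p,e}$ be the sum of $e$ and the tree paths from $p$ to its two ends. We introduce a variable
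$y_{p,e}\in\FF$, and put $y_p(F)=\sum_{e\in F}y_{p,e}$ for $F\subseteq D_p$. Every cycle $F\subseteq D_p$ equals $\sum_{e\in F}C_{p,e}$.

Both ends of a link touching $v$ are within distance $1$ of $v$. So if a chain $F$ is connected as a subgraph of $D$, then any two of
its nodes are within distance $2\tau(F)$ in $D$. For a cheap cycle $F$ with components $F_1,F_2,\ldots$, pick a node $p_j$ of $F_j$ by some
fixed rule. As $\tau(F)\le10\sigma$, we can define the linear form
\[
\val(F)\;=\;\textstyle\sum_jy_{p_j}(F_j).
\]
We impose the equations
\begin{equation}\tag{E1}
y_p(C_{p,e})=y_{p'}(C_{p,e})\qquad\text{for all nodes $p,p'$ and all $e\in D_p$ with }C_{p,e}\subseteq D_{p'} .
\end{equation}

\begin{lemma}\label{lem:cheap}
{\rm(a)} If $b$ is a $k$-labeling, then $y_{p,e}=b(C_{p,e})$ satisfies {\rm(E1)}, and $\val=b$ on cheap cycles.
{\rm(b)} For every solution of {\rm(E1)}, $\val$ is additive on the set of cheap cycles.
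\end{lemma}

\begin{proof}
(a) Let $F\subseteq D_p$ be a cycle with $\tau(F)\le2R+1$. List its links along closed trails, one trail after another. Each partial sum of
$\sum_{e\in F}C_{p,e}$ is contained in the union of $F$ and two tree paths, so its cost is at most $4R+1\le k$. Additivity gives
$y_p(F)=b(F)$. This applies to the cycles in (E1) and to the components of a cheap cycle. Sums of these components cost at most
$10\sigma$, so $\val=b$.

(b) The support of a triple of cheap cycles has $\tau\le20\sigma$. Fix a node $p'$ in one of its components. Let $F_j$ be a component of one of
the three cycles that lies in this component, and let $p=p_j$. For $e\in F_j$, the cycle $C_{p,e}$ is within distance $20\sigma$ of $p$, hence
within $60\sigma$ of $p'$. Summing (E1) over $e\in F_j$ gives $y_p(F_j)=y_{p'}(F_j)$. Thus on each component of the support all three cycles are
evaluated by one linear form $y_{p'}$, and their values sum to zero.
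\end{proof}

\subsection{Splittings and Representatives}\label{subsec:stock}

\begin{observation}\label{obs:split}
There is a constant $w\ge2$ such that every thin chain $\Sigma$ with $\tau(\Sigma)\le20k$ has a \emph{splitting}: a set $Z$ of at most $w$ nodes and a
partition of $\Sigma$ into $w$ parts $P_j$, possibly empty, such that $\tau(P_j)\le\sigma/2$ and every common contact of two parts is in $Z$.
\end{observation}

\begin{proof}
Let $S$ be a set of at most $20k$ vertices with $\Sigma-S=\emptyset$. Root a tree decomposition of width at most $t$ of the contact graph.
Repeatedly take a lowest bag whose subtree contains more than $\sigma/8$ remaining vertices of $S$, add this bag to $Z$, and discard the
subtree with its vertices. This stops after $O(1)$ steps. Each component of the contact graph minus $Z$ has at most $\sigma/8$ vertices of $S$.
Collect the components into $O(1)$ classes with at most $\sigma/4$ vertices of $S$ each. Assign each link to the class containing its contacts
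outside $Z$, or arbitrarily if there are none. Each part has $\tau\le\sigma/4+|Z|\le\sigma/2$.
\end{proof}

For chains $P',P$ and a set $Z$ of nodes, write $P'\preceq_ZP$ if $\partial P'=\partial P$ and $M(P')=fM(P)f^{\mathsf T}$ for some linear map $f$ of
$\FF^{V(\hat G)}$ that fixes the unit vectors of the vertices in $Z$. For $\Phi$-chains, the relation is required in each coordinate separately.

\begin{lemma}\label{lem:order}
The relation $\preceq_Z$ has the following properties.
\begin{enumerate}[{\rm(a)},nosep]
\item It is reflexive and transitive, and $0\preceq_\emptyset F$ for every cycle $F$. If $P'\preceq_ZP$, then $\cost{P'}\le\cost P$.
\item Let $P_1,P_2,\ldots$ be disjoint chains, and let $P'_j\preceq_{Z_j}P_j$. Suppose that $Z_j$ contains every vertex touched by $P_j$ that lies in
$Z$ or is touched by another of these chains. Then $\sum_jP'_j\preceq_Z\sum_jP_j$.
\item For $|Z|=O(1)$, one can assign to each chain, in polynomial time, one of $O(n)$ \emph{signatures}, so that $P'\preceq_ZP$ whenever $P'$ and $P$
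have the same boundary and signature.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), let $f_j$ witness $P'_j\preceq_{Z_j}P_j$. Let $f$ agree with $f_j$ on the vertices of $\hat G$ incident with $P_j$, and fix all
other vertices. By the hypothesis, $f$ is well defined and fixes the vertices in $Z$, and $fM(P_j)f^{\mathsf T}=M(P'_j)$ for all $j$.

For (c), write $x\wedge y=xy^{\mathsf T}+yx^{\mathsf T}$, and let $V_Z$ be the span of the vertices in $Z$. The matrix $M(P)$ is alternating. Bring its image
modulo $V_Z$ to the symplectic form $\sum_{i\le j}u_i\wedge v_i$, and extend the $u_i,v_i$ to a basis of the quotient. Terms of $M(P)$ that pair $u_i$ or $v_i$
with a vector of $V_Z$ can be absorbed by shifting $v_i$ or $u_i$ by this vector. Applying Gaussian elimination to the terms that pair $V_Z$ with the remaining
basis vectors, we reach the form
\[
\textstyle M(P)\;=\;M_0+\sum_{i\le d}s_i\wedge x_i+\sum_{i\le j}u_i\wedge v_i .
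\]
Here $M_0$ is supported on $Z\times Z$, $d\le|Z|$, each $s_i$ is in $V_Z$, and the vectors $x_i,u_i,v_i$ are linearly independent modulo $V_Z$. The signature
is $(M_0,s_1,\ldots,s_d,j)$. For two chains with equal signatures, take a map $f$ that fixes $V_Z$ and sends the vectors $x_i,u_i,v_i$ of one to those of the other.
\end{proof}

\myparagraph{The stock.}
Let $P$ be a $\Phi$-chain, and $Z$ a set of at most $2w+t+1$ nodes outside which $\partial P$ vanishes. The \emph{key} of $P$ at $Z$ consists of $Z$, $\partial P$,
and the signatures of the three coordinates of $P$. There are polynomially many keys.

We build a set of $\Phi$-chains, called the \emph{stock}. It starts with all $\Phi$-chains supported on at most one link. As long as the sum of two members has a
key that no member has, we add this sum. Each step adds a key, so the process takes polynomial time. A \emph{representative} is a coordinate of a member of
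the stock.

\begin{lemma}\label{lem:stock}
Let $P$ be a thin $\Phi$-chain whose boundary vanishes outside a set $Z$ of at most $2w$ nodes. Then the stock contains some $P'\preceq_ZP$.
\end{lemma}

\begin{proof}
We may assume that $P\ne0$. A tree decomposition of the contact graph yields a rooted binary tree, whose leaves are the links of $P$, in which the links below any
tree node $\alpha$ share at most $t+1$ contacts with the remaining links. Let $P_\alpha$ be the part of $P$ below $\alpha$, and let $Z_\alpha$ consist of $Z$ and these shared
contacts. Then $\partial P_\alpha$ vanishes outside $Z_\alpha$.

We find members $P'_\alpha\preceq_{Z_\alpha}P_\alpha$ of the stock from the leaves up. At a leaf take $P_\alpha$ itself. If $\alpha$ has children $\alpha_1,\alpha_2$, then
$P'_{\alpha_1}+P'_{\alpha_2}\preceq_{Z_\alpha}P_\alpha$ by Lemma~\ref{lem:order}(b). Some member of the stock has the same key at $Z_\alpha$ as this sum, and by
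Lemma~\ref{lem:order}(a,c) it can serve as $P'_\alpha$. At the root, $Z_\alpha=Z$.
\end{proof}

For an ordinary chain $P$, applying the lemma to $(P,P,0)$ gives a representative $P'\preceq_ZP$.

\subsection{The Algorithm}

Let $\calK$ be the set of cycles in $\calC_k$ that are sums of at most $w^2$ representatives. We introduce a variable $x_F\in\FF$ for each $F\in\calK$, and the equations
\begin{align}
\val(\delta(r))=1,\quad\val(\delta(v))&=0&&\text{for all }v\in V\setminus\{r\},\tag{E2}\\
x_F&=\val(F)&&\text{for all cheap }F\in\calK,\tag{E3}\\
x_F+x_{F'}+x_{F''}&=0&&\text{for all }F,F',F''\in\calK\text{ with }F+F'+F''=0.\tag{E4}
\end{align}
For bounded $k$ we use the algorithm of Oum and Seymour~\cite{OS07}. For any fixed $k$, it decides in polynomial time whether a symmetric submodular integer-valued
function, such as $\rho$, has a decomposition with all values at most $k$. The whole procedure is Algorithm~\ref{alg:main}.

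\begin{algorithm}[ht]
\caption{Computing the rank-width}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} a connected plane graph $G$ with $n\ge3$ vertices
\For{$k=1,2,\ldots,n$}
  \If{$k<k_0$}
    \State \textbf{if} the algorithm of~\cite{OS07} reports $\rw(G)\le k$ \textbf{then return} $k$
  \Else
    \State compute the stock, the set $\calK$ and the cycles $C_{p,e}$
    \State \textbf{if} the system (E1)--(E4) has no solution over $\FF$ \textbf{then return} $k$
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\myparagraph{Correctness proof.}
By Lemma~\ref{lem:labeling}, we need to show that (E1)--(E4) has a solution if and only if a $k$-labeling exists.

\smallskip\noindent
$(\Leftarrow)$ Given a $k$-labeling $b$, put $y_{p,e}=b(C_{p,e})$ and $x_F=b(F)$. By Lemma~\ref{lem:cheap}(a), this is a solution.

\smallskip\noindent
$(\Rightarrow)$ Fix a solution. A \emph{rewriting} of a thin cycle $F\in\calC_k$ is a splitting $(Z;P_1,\ldots,P_w)$ of $F$ together with representatives $P'_i\preceq_ZP_i$.
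As $\partial P_i\subseteq Z$, a rewriting exists by Observation~\ref{obs:split} and Lemma~\ref{lem:stock}. By Lemma~\ref{lem:order}, the cycle $F'=\sum_iP'_i$ is in $\calK$, and each
$P_i+P'_i$ is a cheap cycle. Define
\begin{equation}\label{eq:value}
b_0(F)\;=\;x_{F'}+\textstyle\sum_i\val(P_i+P'_i).
\end{equation}

\begin{claim}\label{cla:independent}
The value in \eqref{eq:value} does not depend on the rewriting.
\end{claim}

\begin{proof}
Take a second rewriting, with splitting $(\bar Z;\bar P_1,\ldots,\bar P_w)$. Let $P_{ij}=P_i\cap\bar P_j$. These chains share contacts only in $Z\cup\bar Z$, so there are
representatives $P'_{ij}\preceq_{Z\cup\bar Z}P_{ij}$. Let $F''=\sum_{i,j}P'_{ij}$. By symmetry, it suffices to show that the value of the first rewriting is
$x_{F''}+\sum_{i,j}\val(P_{ij}+P'_{ij})$.

Let $P''_i=\sum_jP'_{ij}$, so $P''_i\preceq_ZP_i$ by Lemma~\ref{lem:order}(b). Pass from $F'$ to $F''$ by replacing $P'_i$ with $P''_i$, one index at a time. By
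Lemma~\ref{lem:order}, each intermediate cycle has cost at most $\cost F$, and so it is in $\calK$. Each difference $P'_i+P''_i$ is cheap and in $\calK$. Thus (E3) and (E4) give
$x_{F'}=x_{F''}+\sum_i\val(P'_i+P''_i)$. By Lemma~\ref{lem:cheap}(b),
\[
\textstyle\val(P'_i+P''_i)+\val(P_i+P'_i)\;=\;\val(P_i+P''_i)\;=\;\sum_j\val(P_{ij}+P'_{ij}).
\]
The last step is valid because, by Lemma~\ref{lem:order}, each partial sum of $\sum_j(P_{ij}+P'_{ij})$ has cost at most $2\tau(P_i)\le\sigma$. Summing over $i$ proves the claim.
\end{proof}

Now let $\varphi$ be a thin triple of cost at most $k$. Its support has $\tau\le20k$, so it has a splitting. Apply Lemma~\ref{lem:stock} to the restriction of $\varphi$ to each part.
This gives rewritings of $\varphi_1,\varphi_2,\varphi_3$ simultaneously. In the three formulas~\eqref{eq:value}, the cycles $F'$ form a triple, and so do the cycles $P_i+P'_i$ for each $i$.
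By (E4) and Lemma~\ref{lem:cheap}(b), $b_0(\varphi_1)+b_0(\varphi_2)+b_0(\varphi_3)=0$. By Lemma~\ref{lem:extension}, $b_0$ extends to an additive map $b$ on $\calC_k$.

Finally, each $\delta(v)$ is thin, since the triple $(\delta(v),\delta(v),0)$ has cost $1$ and is therefore irreducible. It has a rewriting with $Z=\emptyset$, one nonempty part, and all
representatives $0$. Since $x_0=0$, we get $b(\delta(v))=\val(\delta(v))$. By (E2), $b$ is a $k$-labeling.

\myparagraph{Running time.}
The numbers $t$, $w$ and $k_0$ are absolute constants, and $D$ has $O(n)$ nodes and links. So the stock, the set $\calK$ and the system (E1)--(E4) have polynomial size and can be
written down in polynomial time. The system is solved by Gaussian elimination, for at most $n$ values of $k$. This proves Theorem~\ref{thm:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
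\section{The Skeleton -- Proof of Lemma~\ref{lem:skeleton}}\label{sec:skeleton}

Let $\Sigma$ be the support of $\varphi$, and recall that its contact graph is connected.

\myparagraph{The graph.}
Take a maximal matching of $\Sigma$ in $\hat G$, and let $S$ be the set of vertices of $G$ that it covers. Every link of $\Sigma$ touches a vertex of $S$. Choose one such vertex as its
\emph{owner}. Let $I$ be the simple graph on the contacts of $\Sigma$ in which the owner of each link is adjacent to the other contacts of that link. It is connected. It is also planar, being
a subgraph of the graph obtained from $G$ by adding a vertex in each face, adjacent to the boundary of this face.

The nodes outside $S$ are pairwise nonadjacent in $I$. We obtain $Q$ by deleting those of degree $1$ and suppressing those of degree $2$, keeping parallel edges.

\myparagraph{The flow and the pieces.}
For $W\subseteq V(Q)$ and $F\subseteq\Sigma$, let $F^W$ consist of the links of $F$ with owner in $W$, and define $\varphi^W$ coordinatewise. The \emph{shadow} of a crossing link with owner $s$ and ends
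$f,f'$ is $(s,f)+(s,f')$, and the shadow of a corner link is itself. Extend this linearly. Taking shadows preserves boundaries, and the links used are edges of $I$. So the shadow $\bar\varphi$ of
$\varphi$ is a flow on $I$. It vanishes at the deleted nodes and passes unchanged through the suppressed ones, so it induces a flow $a$ on $Q$.

Let $\bar\varphi_W$ be the restriction of $\bar\varphi$ to those edges of $I$ that make up the edges of $Q$ with an end in $W$. It agrees with the shadow of $\varphi^W$ on all corner links $(s,f)$ with
$s\notin N(W)$. Define $\varphi[W]$ as the sum of $\varphi^W$, its shadow, and $\bar\varphi_W$. Then $\partial\varphi[W]=\partial\bar\varphi_W$, which is (s1), and
\begin{equation}\label{eq:tidy}
\cost{\varphi[W]+\varphi^W}\;\le\;|N(W)| .
\end{equation}

\myparagraph{Property (s2).}
Let $F\subseteq\Sigma$ and $Y=N(W)\cap V$. Suppose that a vertex $y$ is touched both by a link of $F^W-Y$, with owner $s\in W$, and by a link of $(F+F^W)-Y$, with owner $s'$. Then
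$s'\notin W\cup N(W)$ and $y\notin N(W)$. In $I$, the vertex $y$ is equal or adjacent to each of $s,s'$. If $y\in V(Q)$ then $y\in W$, and if $y\notin V(Q)$ then $s$ and $s'$ are adjacent in $Q$. Either way
$s'\in W\cup N(W)$, a contradiction. So Observation~\ref{obs:cost} gives
\[
\cost{F+F^W}+\cost{F^W}\;\le\;\cost F+2|N(W)| .
\]
Apply this to $W_1,W_2,\ldots$ in turn, starting with $F=\varphi_i$ and each time removing $F^{W_j}$. Together with \eqref{eq:tidy}, this proves (s2).

\myparagraph{Property (s3).}
The upper bound follows from $\tau(\varphi_i^W)\le|W|$ and \eqref{eq:tidy}. For the other bound, consider the matching link at a vertex of $S\cap W$. Its owner is either in $W$, or is its other end and lies
in $N(W)$. So $\nu(\Sigma^W)\ge(|S\cap W|-|N(W)|)/2$. Any two coordinates cover $\Sigma^W$, so at least two coordinates $i$ have $\nu(\varphi_i^W)\ge\nu(\Sigma^W)/2$. By Observation~\ref{obs:cost}(c), they satisfy
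$|S\cap W|\le20\cost{\varphi^W_i}+|N(W)|$.

Each vertex of $W\setminus S$ has at least three neighbors in $S\cap(W\cup N(W))$. By Observation~\ref{obs:euler},
\[
|W|\;\le\;3|S\cap W|+2|N(W)|\;\le\;60\cost{\varphi^W_i}+5|N(W)| .
\]
With \eqref{eq:tidy} this gives (s3). For $W=V(Q)$ it gives $q\le60\cost\varphi$.

\myparagraph{Property (s4).}
The ends of an edge of $I$ are joined by a path of at most two corner links in $\cl(\Sigma)$, so the ends of an edge of $Q$ are joined by at most four. The given map is the boundary of an assignment of values
to the edges of a spanning forest of $Q[R]$. Replacing each forest edge by its path uses at most $4|R|$ links.

\myparagraph{Property (s5).}
For each crossing link of $\Sigma$, the edge of $G$ that it crosses belongs to $I$. Subdivide each such edge to get a graph $I'$, so $\tw(I')\le\max(\tw(Q),2)$. Joining each subdivision vertex to the ends of its
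link gives a planar graph $I''$. The ends of each added edge are at distance at most $2$ in $I'$, through the owner of the link. Dragan, Fomin and Golovach~\cite{DFG11} proved that if a spanning subgraph of a planar
graph of treewidth $h$ stretches distances by a factor of at most $d$, then it has treewidth $\Omega(h/d)$. Hence $\tw(I'')=O(\tw(Q)+1)$. In a tree decomposition of $I''$, replace each subdivision vertex by its at
most four neighbors. The result is a tree decomposition of the contact graph of $\Sigma$, which proves (s5).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maximum Matching Width -- Proof of Theorem~\ref{thm:mm}}\label{sec:mm}

Redefine the cost by $\cost F=\nu(F)$, and put $\rho(X)=\nu(\delta(X))$. This function is symmetric and submodular~\cite{ST16}, so the results we quoted from~\cite{RS91} and~\cite{OS07} apply to it.
Observation~\ref{obs:cost} remains true. For the equality in its part~(b), extend a maximum matching of $F-Y$ by a pendant edge at each vertex of $Y$.

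The only other place where we used the rank is the definition of $\preceq_Z$, together with Lemma~\ref{lem:order}. We now write $P'\preceq_ZP$ if $\partial P'=\partial P$ and $\nu(P'-Y)\le\nu(P-Y)$ for all
$Y\subseteq Z\cap V$. Part~(a) of Lemma~\ref{lem:order} is immediate. For (c), the signature is the map $Y\mapsto\nu(P-Y)$. Its values lie between $\nu(P)-|Z|$ and $\nu(P)$, so there are $O(n)$ signatures.

For (b), fix $Y\subseteq Z\cap V$ and a maximum matching of $(\sum_jP'_j)-Y$. Assign each of its edges to a chain $P'_j$ that contains it. Let $Y_j$ be the set of vertices in $Z_j$ not covered by the edges assigned
to $P'_j$. The number of these edges is at most $\nu(P'_j-Y_j)\le\nu(P_j-Y_j)$.

A vertex touched by two chains $P_j,P_{j'}$ lies in $Z_j\cap Z_{j'}$, and hence in $Y_j\cup Y_{j'}$. A vertex of $Y$ touched by $P_j$ lies in $Y_j$. So the chains $P_j-Y_j$ are vertex-disjoint and avoid $Y$, and
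$\sum_j\nu(P_j-Y_j)\le\nu\bigl((\sum_jP_j)-Y\bigr)$. This proves (b). With these changes, Algorithm~\ref{alg:main} computes the maximum matching width in polynomial time.

\end{document}
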